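\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\bf #1. }}{\ $\diamond$\bigskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Mixing for an infinite lattice of coupled geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is an old question whether an infinite interacting Hamiltonian system is ergodic in thermal equilibrium. We answer it for lattices of weakly coupled geodesic flows whose interaction is nonnegative, is cut off at low and high speeds, and vanishes near one closed geodesic. In every dimension and at every temperature, each extremal Gibbs measure is mixing.
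\end{abstract}

\section*{Introduction}

In the early 1970s Volkovysskii and Sinai \cite{VS} proved that the infinite ideal gas is ergodic and mixing under its time evolution. Similar theorems soon followed for hard rods on a line \cite{Si,AGL} and for harmonic crystals \cite{LL}. All of these systems can be solved explicitly. For anharmonic lattices the infinite dynamics was constructed in the same decade \cite{LLL}, but its ergodicity has been much harder to approach.

One natural class of lattices carries a chaotic Hamiltonian system at each site, with a weak interaction through which neighbors exchange energy. These are standard models of heat conduction; see the surveys \cite{Ku,Li}. In the model of Dolgopyat and Liverani \cite{DL}, the system at each site is a geodesic flow in negative curvature. We study the following version of it.

Let $\Sigma$ be a closed, connected, oriented hyperbolic surface. Fix $\lambda>1$, as large as we please, and let
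$$M=\{(q,p)\in T^*\Sigma : 1<|p|<\lambda\}.$$
Let $\chi$ be a smooth function on $[1,\lambda]$ that is positive in the interior and has simple zeros at the endpoints. It may equal $1$ outside small neighborhoods of the endpoints. On $M^{\Z^d}$ consider the formal Hamiltonian
\begin{equation}\label{e=H}
H=\sum_j \tfrac12|p_j|^2+\eps^2\sum_{j\sim k}\chi(|p_j|)\,\chi(|p_k|)\,V(q_j,q_k),
\end{equation}
where the second sum runs over unordered pairs of nearest neighbors. It generates a flow $\phi^t$ that preserves every Gibbs measure of $H$. A cutoff of this form at low speeds is already used in \cite{DL}, because a particle whose kinetic energy is comparable to the potential need not move hyperbolically.

\medskip\noindent{\bf Definition.} A smooth symmetric function $V$ on $\Sigma\times\Sigma$ is a {\em window potential} if $V\geq0$, $V\not\equiv0$, and $V$ is supported in $\mathcal O\times \mathcal O$ for some compact set $\mathcal O\subset\Sigma$ that misses a closed geodesic.
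\medskip

Thus two neighbors interact only while both are in the window $\mathcal O$. Any small disk can serve as a window, and so can the complement of a thin neighborhood of a closed geodesic. We prove:

\begin{theorem}\label{t=main}
Let $d\geq1$ and let $V$ be a window potential. There is $\eps_0>0$ such that, for $0<\eps<\eps_0$ and every inverse temperature $\beta\in\R$, the flow $\phi^t$ is mixing with respect to every extremal Gibbs measure $\mu$.
\end{theorem}

Extremal Gibbs measures always exist, and the Gibbs measure is unique when $|\beta|\eps^2$ is small \cite{Ge}. An immediate consequence of the theorem is return to equilibrium.

\begin{corollary}
In the setting of Theorem~\ref{t=main}, let $\psi$ be bounded and measurable. The time averages of $\psi$ converge $\mu$-almost everywhere to $\int\psi\,d\mu$. Moreover, $\int\psi\circ\phi^t\,d\nu\to\int\psi\,d\mu$ for every probability measure $\nu\ll\mu$.
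\end{corollary}

The earlier results on lattices of chaotic systems that we know of each make one of the following restrictions.
\begin{itemize}
\item {\em Finitely many sites.} Bunimovich, Liverani, Pellegrinotti and Suhov \cite{BLPS} proved ergodicity for finite arrays of confined billiard balls. The diffusion limit in \cite{DL} is taken on a fixed finite set of sites, as the coupling tends to zero.
\item {\em No neutral directions.} Infinite lattices of expanding or Anosov maps are mixing at weak coupling \cite{BS,PeS}, but they have no conserved energy.
\item {\em No feedback.} In \cite{BK,CLO} the conserved quantity is driven by a chaotic system on which it does not act back.
\end{itemize}
The system (\ref{e=H}) is infinite, autonomous and fully coupled, and $\eps$ is fixed. It is partially hyperbolic, with two neutral directions at every site.

In finite dimensions, ergodicity of partially hyperbolic systems is proved by the julienne method of Grayson, Pugh and Shub \cite{GPS,PS} and Burns and Wilkinson \cite{BW}. There, the density of an invariant set in a small neighborhood is carried along stable and unstable leaves, using the weak distortion of the center direction. That method rests on the Lebesgue density theorem and loses a constant depending on the dimension at each step. We also carry local averages along stable and unstable leaves. Our comparison, Proposition~\ref{p=transport}, has instead an additive error, which is a power of the size $\delta$ of the neighborhood. This lets us handle a number of sites that grows like a power of $|\log\delta|$. We use it to move all the particles on the boundary of a large box onto a closed geodesic that avoids the window. The box is then isolated, and inside it only the total energy matters.

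The cutoff and the window are both used in the proof, and we obtain no rate of mixing. In particular we leave open:

\medskip\noindent{\bf Question.} Does Theorem~\ref{t=main} hold for a generic smooth potential $V$?
\medskip

In Section~\ref{s=main} we reduce Theorem~\ref{t=main} to three propositions. They are proved in Sections~\ref{s=transport}, \ref{s=freeze} and \ref{s=energy}.

\section{Preliminaries}

\subsection{Notation}

For $j\in\Z^d$, $|j|$ is the maximum norm. A configuration $x\in M^{\Z^d}$ has coordinates $x_j$, and $x^t=\phi^t(x)$. We write $\nu(F)=\int F\,d\nu$. A function is {\em local} if it depends on finitely many coordinates.

The constant implicit in $O(\eps)$ depends only on $d,\Sigma,\lambda,\chi$ and $V$, and $\eps$ is chosen small in terms of these data. Other constants, denoted $C$, may also depend on $\eps$ and $\beta$. No constant depends on a site or a configuration.

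\subsection{Coordinates}

Write a point of $M$ as $(z,\rho)$, where $z\in T^1\Sigma=\pi_1(\Sigma)\backslash PSL(2,\R)$ and $\rho=|p|$. Let $T,S,U$ generate the geodesic flow and the stable and unstable horocycle flows, so that $[T,S]=S$ and $[T,U]=-U$. The vector field $E=\eps\chi(\rho)\partial_\rho$ is complete. Hence $M$ is a homogeneous space of $PSL(2,\R)\times\R$, whose Lie algebra $\g$ has the basis $S,U,T,E$. We declare this frame orthonormal, and let $\dist$ be the minimum of $1$ and the Riemannian distance. The frame fields at site $j$ are $S_j,U_j,T_j,E_j$, and $\nabla_j$ is the corresponding gradient. Points near $x$ are written $x\exp v$, site by site.

The Hamiltonian vector field has the form
$$X=\sum_j(\rho_jT_j+\eps P_j),$$
where $P_j$ is a vector at site $j$ that depends only on $x_j$ and its neighbors. All frame derivatives of $P_j$ are bounded, uniformly in $\eps\leq1$. In particular,
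\begin{equation}\label{e=speed}
\dot\rho_j=-\eps^2\sum_{k\sim j}\chi(\rho_j)\chi(\rho_k)\,T_jV(q_j,q_k).
\end{equation}
The linearized equation is $\dot v=A(x^t)v$, where $[X,Z]=-AZ$ for each frame field $Z$. We have $A=A_0+\eps A_1$, where $A_1$ is a nearest neighbor matrix with bounded derivatives and
$$A_0S_j=-\rho_jS_j,\qquad A_0U_j=\rho_jU_j,\qquad A_0T_j=A_0E_j=0.$$

Let $\cD$ be the algebra of functions $G$ that are continuous in the product topology, together with their first derivatives, and satisfy $\sup|G|+\sum_j\sup|\nabla_jG|<\infty$. Picard iteration and Gronwall's inequality show that $\phi^t$ exists, that it is smooth in each coordinate, and that the derivatives of $x^t_j$ with respect to $x_k$ decay exponentially in $|j-k|$. Thus $\phi^t$ preserves $\cD$. The same applies on bounded time intervals to the other lattice equations below, so the sums in our differential identities converge uniformly.

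\subsection{Gibbs measures}

Fix an extremal Gibbs measure $\mu$. Given the coordinates outside a finite set, its conditional measure is Liouville measure weighted by $e^{-\beta H}$. So each frame field $Z$ has a divergence $\dv Z$, a local function with bounded derivatives, such that
$$\mu(ZG+G\dv Z)=0\qquad(G\in\cD).$$
Divergences are always taken with respect to $\mu$, and $\|\cdot\|_1$ is the norm of $L^1(\mu)$. The flow that moves only the sites of a box preserves the conditional measures on that box. Letting the box grow shows, as in \cite{LLL}, that $\phi^t$ preserves $\mu$. Extremality means that the tail $\sigma$-algebra is trivial \cite[Theorem 7.7]{Ge}.

\begin{lemma}\label{l=smooth}
Let $\nu=G\mu$ and $\nu'=G'\mu$ be probability measures with $G,G'\in\cD$ and $1+\|\nabla_jG\|_1+\|\nabla_jG'\|_1\leq K_j$. Suppose they have a coupling $(y,y')$ with $\dist(y_j,y_j')\leq\ell_j$ for all $j$. If $|F|\leq1$, then
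$$|\nu(F)-\nu'(F)|\leq C\sum_j\sqrt{K_j\ell_j}.$$
\end{lemma}

\begin{proof}
We may assume that each $K_j\ell_j$ is small and, by approximation in $L^1(\mu)$, that $F$ is local. Multiply each coordinate on which $F$ depends by $\exp(\eta_j\xi_j)$. Here $\eta_j=\sqrt{\ell_j/K_j}$, and the $\xi_j\in\g$ are independent with a fixed smooth, compactly supported density. Perturbing only the $j$th coordinate changes $\nu$ and $\nu'$ by at most $C\eta_jK_j$ in total variation. Since Markov operators contract total variation, these errors add. The average of $F$ over the perturbation is $C/\eta_j$-Lipschitz in $y_j$, so its values at $y$ and $y'$ differ by at most $C\sum_{\ell_j>0}\ell_j/\eta_j$.
\end{proof}

\subsection{Stable and unstable fields}

As usual for hyperbolic lattices \cite{PeS}, we work with matrices that decay off the diagonal. A {\em weight} is a positive function $\omega$ on $\Z^d$ with $\omega_j\leq e^{|j-k|}\omega_k$. For a block matrix $Q=(Q_{kl})$, set
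$$\|Q\|=\sum_{n}e^{4|n|}\sup_l|Q_{l+n,l}|,\qquad
\|Q\|_\omega=\sum_ne^{3|n|}\sup_l\omega_l|Q_{l+n,l}|.$$
The first norm is submultiplicative, and both $\|QQ'\|_\omega$ and $\|Q'Q\|_\omega$ are at most $\|Q\|_\omega\|Q'\|$. Let
$$\theta=\frac1{4\lambda},\qquad d_\omega(x,y)=\sup_l\omega_l\dist(x_l,y_l)^\theta.$$
The quantity $\sup_l\omega_l^{1/\theta}\dist(x^t_l,y^t_l)$ grows at exponential rate at most $\lambda+O(\eps)\leq2\lambda$. Hence
\begin{equation}\label{e=sep}
d_\omega(x^t,y^t)\leq e^{|t|/2}d_\omega(x,y).
\end{equation}

\begin{lemma}\label{l=fields}
There are vector fields $Y^s_j$, forming the columns of a matrix $Y^s$, with the following properties.
\begin{enumerate}
\item $\|Y^s-I\|=O(\eps)$, where $I$ is the matrix with columns $S_j$.
\item $D\phi^tY^s(x)=Y^s(x^t)c_t(x)$, where $c_t$ is invertible and $\|c_t\|\leq e^{-t/2}$ for $t\geq0$.
\item $\|Y^s(x)-Y^s(y)\|_\omega\leq O(\eps)\,d_\omega(x,y)$ for every weight $\omega$.
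\item There are functions $f_j$ with $|f_j|\leq C$ and $\mu(Y^s_jG+f_jG)=0$ for all $G\in\cD$.
\item If $A$ is block diagonal along the orbit of $x$ for some partition of $\Z^d$, then so is $Y^s(x)$, and each of its blocks is determined by that block of $A$.
\end{enumerate}
Reversing time gives fields $Y^u_j$ close to $U_j$ with the corresponding properties. At a site that never interacts, $Y^s_j=S_j$ and $Y^u_j=U_j$.
\end{lemma}

\begin{proof}
Use the superscript $s$ for components along the $S_j$ and $n$ for the others. Solve the Riccati equation
\begin{equation}\label{e=ric}
(\partial_t-X)\Gamma=\Gamma a-A^{ns}-A^{nn}\Gamma,\qquad a=A^{ss}+A^{sn}\Gamma,\qquad \Gamma_0=0.
\end{equation}
This is an ordinary differential equation along each curve $r\mapsto(t-r,x^r)$. The terms coming from $A_0$ multiply each scalar entry of $\Gamma$ by a number in $[-2\lambda,-1]$. The others are $\eps$ times a quadratic polynomial in $\Gamma$ with bounded coefficients. By Duhamel's formula, $\|\Gamma_t\|=O(\eps)$, and a perturbation made at $x^r$ reaches $x$ damped by $e^{-3r/4}$. So $\Gamma_t$ converges uniformly to a limit $\Gamma_\infty$. Put $Y^s=I+\Gamma_\infty$. Properties 1 and 5 and the last assertion are clear. Property 3 follows from the damping and (\ref{e=sep}), since the right sides of (\ref{e=ric}) at $x^r$ and $y^r$, for the same $\Gamma$, differ by $O(\eps)d_\omega(x^r,y^r)$ in $\|\cdot\|_\omega$.

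For the columns $Y_j$ of $I+\Gamma_t$, equation (\ref{e=ric}) says that
\begin{equation}\label{e=comm}
\partial_tY_j-[X,Y_j]=\sum_la_{lj}Y_l.
\end{equation}
In the limit this gives property 2, with $\dot c_t=a(x^t)c_t$, because $a=A_0^{ss}+O(\eps)$.

It remains to bound $\dv Y_j$ uniformly in $t$. By (\ref{e=comm}), the derivative of $\Gamma_t$ along $Y_j$ satisfies
$$(\partial_t-X)(Y_j\Gamma)=Y_j\big(\Gamma a-A^{ns}-A^{nn}\Gamma\big)+\sum_la_{lj}\,Y_l\Gamma.$$
The right side multiplies each entry of $Y_j\Gamma$ by a number at most $-2$, up to an error of norm $O(\eps)(1+\sup_l\|Y_l\Gamma\|)$. Thus $\|Y_j\Gamma\|=O(\eps)$, and then $\|Y_ja\|=O(\eps)$. Taking the divergence of (\ref{e=comm}), and using the invariance of $\mu$, we get
\begin{align*}
(\partial_t-X)\dv Y_j&=\sum_l\big(a_{lj}\dv Y_l+Y_la_{lj}\big)\\
&=-\rho_j\dv Y_j+O(\eps)\big(1+\sup_l|\dv Y_l|\big).
\end{align*}
At $t=0$ we have $\dv Y_j=\dv S_j$, so $|\dv Y_j|\leq C$ for all $t$. Let $f_j$ be a weak-$*$ limit point as $t\to\infty$.
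\end{proof}

\subsection{The Hopf argument}

We use the Hopf argument for mixing, in the form due to Babillot \cite{Ba} and Coud\`ene \cite{Co}. Let $\cH^\pm$ be the closed span of all weak limits of sequences $\psi\circ\phi^{t_n}$, with $\psi\in L^2(\mu)$ and $t_n\to\pm\infty$. These spaces are invariant under the flow.

\begin{lemma}\label{l=hopf}
The spaces $\cH^+$ and $\cH^-$ coincide. If $F$ lies in this space $\cH$ and $|F|\leq1$, then
$$|\mu(F\cdot Y^s_jG)|+|\mu(F\cdot Y^u_jG)|\leq C\|G\|_1\qquad(G\in\cD).$$
\end{lemma}

\begin{proof}
If $\psi\perp\cH^-$, then $\psi\circ\phi^{-t}\to0$ weakly as $t\to\infty$. The autocorrelation of $\psi$ is even, so $\psi\circ\phi^t\to0$ weakly as well. Decomposing an arbitrary function along $\cH^-$ and its complement gives $\cH^+\subset\cH^-$. The other inclusion is symmetric.

For $\psi\in\cD$, properties 4 and 2 give
$$\mu\big(\psi\circ\phi^t\cdot(Y^s_jG+f_jG)\big)=-\mu\big(G\cdot Y^s_j(\psi\circ\phi^t)\big)\longrightarrow0\qquad(t\to+\infty).$$
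Since $\cD$ is dense in $L^2(\mu)$, the function $Y^s_jG+f_jG$ is orthogonal to $\cH^+$. This gives the bound for $Y^s_j$, and the bound for $Y^u_j$ follows by reversing time.
\end{proof}

\subsection{Links and their holonomy}

The hyperbolic part of $A$ can be canceled using only stable and unstable vectors. Let $S_j^*$ and $U_j^*$ be the coordinate functionals, and define
$$\tilde A=A+\sum_j\rho_j\big(Y^s_j\otimes S_j^*-Y^u_j\otimes U_j^*\big).$$
By Lemma~\ref{l=fields}, $\|\tilde A\|=O(\eps)$ and $\|\tilde A(x)-\tilde A(y)\|_\omega\leq O(\eps)d_\omega(x,y)$. Let $L_t(x)$ be the solution operator of $\dot v=\tilde A(x^t)v$. Then $\|L_t^{\pm1}\|\leq e^{O(\eps)|t|}$.

Let $B\subset\Z^d$ be finite, and let $r_j$ be the distance from $j$ to $B$. A pair $(x,x')$ is a {\em $B$-link} if
$$\dist(x^t_j,x'^{\,t}_j)\leq C_0e^{-|t|/2-r_j}\qquad(j\in\Z^d),$$
either for all $t\geq0$ or for all $t\leq0$. Here $C_0$ is a constant, independent of $\eps$, that is large enough for the links built in Sections~\ref{s=freeze} and \ref{s=energy}. As for fiber bunched cocycles \cite{BGV}, a link has a {\em holonomy}
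$$\Theta=\lim L_t(x')^{-1}L_t(x),$$
where $t\to+\infty$ or $t\to-\infty$ according to the type of the link. Indeed, take the weight $\omega_j=e^{\theta r_j}$. The $t$-derivative of $L_t(x')^{-1}L_t(x)$ has $\|\cdot\|_\omega$-norm at most $O(\eps)e^{(O(\eps)-\theta/2)|t|}$. So the limit exists, and
\begin{equation}\label{e=hol}
\|\Theta-\mathrm{Id}\|_\omega=O(\eps),\qquad\|L_t(x')\Theta-L_t(x)\|_\omega\leq Ce^{-\theta|t|/3}.
\end{equation}

Fix a closed orbit $\gamma\subset T^1\Sigma$ of the geodesic flow whose projection misses $\mathcal O$. Site $j$ is {\em frozen} if $z_j\in\gamma$. A frozen site moves along $\gamma$ forever, and its interactions vanish near its orbit. We call $B$ {\em isolated} if every site outside $B$ with a neighbor in $B$ is frozen. The sites of $B$ then form a closed Hamiltonian system. Its energy $\cE_B$ is the sum of the terms of $H$ that involve only sites of $B$. We write $\cE_j=\rho_j^2/2$.

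\begin{lemma}\label{l=isolated}
Let $(x,x')$ be a $B$-link such that $x=x'$ off $B$ and $B$ is isolated. Then $\Theta$ is block diagonal and is the identity off $B$. Moreover $\cE_B(x')=\cE_B(x)$ and $d\cE_B(x')\,\Theta=d\cE_B(x)$.
\end{lemma}

\begin{proof}
The first claim follows from property 5. The function $\cE_B$ is conserved, so it takes the same value on the two asymptotic orbits, and by property 2 its differential annihilates $Y^s$ and $Y^u$. Hence $d\cE_B(x^t)L_t(x)=d\cE_B(x)$, and likewise for $x'$. Now let $|t|\to\infty$ and use (\ref{e=hol}).
\end{proof}

\section{The main theorem}\label{s=main}

The following statement is the heart of the paper.

\begin{theorem}\label{t=const}
Every bounded function in $\cH$ is constant.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t=main}]
Let $\psi$ be bounded. Every weak limit point of $\psi\circ\phi^t$ as $t\to\infty$ is a bounded element of $\cH$, and so equals $\mu(\psi)$. By weak compactness, $\psi\circ\phi^t\to\mu(\psi)$ weakly. This is mixing.
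\end{proof}

From now on $F$ is a Borel function in $\cH$ with $|F|\leq1$. We introduce a scale $\delta$, which tends to $0$ while $\eps$ stays fixed, and put
$$R=\lceil(\log\delta)^2\rceil,\qquad \kappa=\theta/20,$$
$$D=\{|j|\leq2R\},\qquad\partial D=\{|j|=2R+1\},\qquad\Lambda=\{|j|\leq4R\}.$$
A quantity is {\em tame} if it is at most $\exp(C\sqrt{|\log\delta|})$. Powers of $R$ are tame, while $e^{-cR}$ is smaller than any power of $\delta$. For measures $\nu$ and $\nu'$, we write $\nu\approx\nu'$ if $|\nu(F)-\nu'(F)|\leq C\delta^c$, with $C$ and $c>0$ uniform in all the choices being made. The two ends of a tame number of such relations, all with the same constants, are again related.

A probability measure $\nu=G\mu$ is a {\em $K$-packet at $x$ on a set $\Lambda'$} if $G\in\cD$ is local and
\begin{itemize}
\item $\|\nabla_jG\|_1\leq K/\delta$ for every $j\in\Z^d$;
\item $\dist(y_j,x_j)\leq K\delta$ for $j\in\Lambda'$ and all $y$ in the support of $\nu$.
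\end{itemize}
When they are not mentioned, $K$ is tame and $\Lambda'=\Lambda$.

Let $(x,x')$ be a $B$-link with $B\subset D\cup\partial D$. Let $\Theta'$ be the submatrix of $\Theta$ indexed by the sites with $r_j\leq R/2$. The {\em map of the link} is
$$h:\ x\exp v\longmapsto x'\exp(\Theta'v)$$
on these sites, and the identity on all others. By (\ref{e=hol}), $\Theta'$ and its inverse have norm at most $2$ on $\ell^1$ and on $\ell^\infty$. In exponential coordinates, the conditional densities of $\mu$ have bounded logarithmic derivative at each site. Also $\dist(x_j,x_j')\leq C_0e^{-R/2}$ at the sites that $h$ leaves alone. Therefore $h$ takes $K$-packets at $x$ to $CK$-packets at $x'$, for $1\leq K\leq\delta^{-\kappa}$.

The first proposition says that this map hardly changes the average of $F$.

\begin{proposition}\label{p=transport}
Let $h$ be the map of a $B$-link $(x,x')$. If $\nu$ is a $\delta^{-\kappa}$-packet at $x$ on $\{r_j\leq R\}$, then $h_*\nu\approx\nu$.
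\end{proposition}

The second says that two links suffice to freeze any finite set.

\begin{proposition}\label{p=freeze}
For every $x$ and every finite $B$ there are $B$-links $(x,x')$ and $(x',x'')$ such that all sites of $B$ are frozen in $x''$. Each $\chi(\rho_j)$ changes by a bounded factor. If $B$ is isolated in $x$, then $x=x'=x''$ off $B$.
\end{proposition}

Call a configuration {\em sealed} if all sites of $\partial D$ are frozen and $\max_{j\in D}1/\chi(\rho_j)$ is tame. Call two packets {\em matched} if they have a coupling $(y,y')$ in which $y=y'$ off $D$ and $\delta^{-2}|\cE_D(y)-\cE_D(y')|$ is tame. The third proposition says that $F$ sees the inside of a sealed box only through its energy.

\begin{proposition}\label{p=energy}
Let $x$ and $x'$ be sealed configurations that agree off $D$ and satisfy $\cE_D(x)=\cE_D(x')$. If $\nu$ and $\nu'$ are matched packets at $x$ and $x'$, then $\nu\approx\nu'$.
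\end{proposition}

Granting these, we can finish the argument.

\begin{proof}[Proof of Theorem~\ref{t=const}]
By a {\em local field} we mean a finite combination of frame fields whose coefficients are local functions, bounded with all their derivatives. We first show that
\begin{equation}\label{e=micro}
\mu(F\dv W)=0\quad\hbox{for every local field $W$ with $WH=0$.}
\end{equation}
By differentiation, it is enough to prove that $g_*\mu(F)=\mu(F)$ for each map $g$ in the flow of $W$. Take $\delta$ so small that $g$ involves only sites with $|j|<R$.

Fix a smooth bump function $\psi\geq0$ supported in the unit ball of $\g$. For $x\in M^\Lambda$ let $\psi_x(x\exp v)=c_\delta\prod_{j\in\Lambda}\psi(v_j/\delta)$, where $c_\delta$ is chosen so that $\int\psi_x\,dx\equiv1$ for Haar measure $dx$. Then
$$\mu=\int\nu_x\,\mu(\psi_x)\,dx,\qquad \nu_x=\psi_x\mu/\mu(\psi_x).$$
Extend $x$ arbitrarily outside $\Lambda$. Each $\nu_x$ is a $C$-packet at $x$. Discard those $x$ for which $\chi(\rho_j)<e^{-\sqrt{|\log\delta|}}$ at some $j\in D$. Their total weight is at most $CR^de^{-\sqrt{|\log\delta|}}$, which tends to $0$.

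For any other $x$, apply Proposition~\ref{p=freeze} with $B=\partial D$. The resulting $x''$ is sealed. Let $h$ be the composition of the maps of the two links. The map $g$ does not involve the sites with $r_j\leq R$. So it commutes with $h$, and both $\nu_x$ and $g_*\nu_x$ are packets at $x$ on these sites. Proposition~\ref{p=transport} gives
$$\nu_x\approx h_*\nu_x,\qquad g_*\nu_x\approx g_*h_*\nu_x.$$
The measures on the right are packets at $x''$ and $g(x'')$. They are matched, since $g$ preserves $\cE_D$. By Proposition~\ref{p=energy}, $\nu_x\approx g_*\nu_x$. Integrating over $x$ and letting $\delta\to0$ proves (\ref{e=micro}).

Now let $W$ be any local field. We let a distant site $k$ absorb the change in energy. Put
$$b_k=E_kH=\eps\chi(\rho_k)(\rho_k+O(\eps^2))>0.$$
The local field $b_kW-(WH)E_k$ annihilates $H$. For $|k|$ large, (\ref{e=micro}) therefore reads
$$\mu(F\dv W\cdot b_k)=\mu(F\cdot WH\cdot\dv E_k).$$
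By tail triviality and backward martingale convergence, the two sides are $\mu(F\dv W)\mu(b_k)+o(1)$ and $\mu(F\cdot WH)\mu(\dv E_k)+o(1)$ as $|k|\to\infty$. We have $\mu(\dv E_k)=0$. Also $\mu(b_k)$ is bounded below, because the one-site conditional measures are uniformly equivalent to Liouville measure. Hence $\mu(F\dv W)=0$.

Thus all derivatives of $F$ vanish in the sense of distributions. Since $M$ is connected, $F$ is almost everywhere independent of any finite set of coordinates. It is then tail measurable, and so constant.
\end{proof}

\section{Packet transport}\label{s=transport}

We prove Proposition~\ref{p=transport} for a link with $t\geq0$; the other case follows by reversing time. We let the packets $\nu$ and $\nu'=h_*\nu$ flow until the time
$$n=(2/\theta)|\log\delta|,$$
with a feedback that keeps them from spreading. The feedback acts along stable and unstable vectors, so $F$ barely notices it. At time $n$ the two packets will nearly coincide. We take $\eps$ so small that the factors $e^{O(\eps)n}$ below are at most $\delta^{-\kappa/2}$.

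Sites far from $B$ are not localized, and their influence moves inward. So we apply the feedback only on the shrinking set
$$B_t=\{j: r_j\leq0.9R-8\lambda^2t\}.$$
For $0\leq t\leq n$ this set contains $\{r_j\leq0.8R\}$. Writing $y_l=x^t_l\exp v_l$, let $\sigma_l(y)$ and $\upsilon_l(y)$ be the $S$- and $U$-coordinates of $v_l$, smoothly cut off outside a ball of fixed radius. Define
$$\mathcal C_t(y)=\sum_{l\in B_t}\rho_l(x^t)\big(\sigma_l(y)\,\bar Y^s_l-\upsilon_l(y)\,\bar Y^u_l\big),$$
where $\bar Y^s_l$ and $\bar Y^u_l$ are the fields with the constant frame coefficients $Y^s_l(x^t)$ and $Y^u_l(x^t)$. Let $y(t)$ be the trajectory of $X+\mathcal C_t$ with initial law $\nu$, and let $\nu_t=G_t\mu$ be its law at time $t$. Then $G_t\in\cD$ and
\begin{equation}\label{e=cont}
\partial_tG_t+XG_t+\dv(G_t\mathcal C_t)=0.
\end{equation}
Define $y'(t)$ and $\nu'_t$ in the same way from $x'$, with $y'(0)=h(y(0))$. The next two lemmas apply to both processes. They use the weight
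$$w_j(t)=\exp\Big(\frac\theta2\,(r_j-0.9R+8\lambda^2t)_+\Big),$$
which equals $1$ on $B_t$ and grows at rate $\lambda$ off $B_t$.

\begin{lemma}\label{l=size}
For $0\leq t\leq n$ and all $j$,
$$\dist(y_j(t),x^t_j)\leq\delta^{1-3\kappa}w_j(t),\qquad\|\nabla_jG_t\|_1\leq\delta^{-1-3\kappa}w_j(t).$$
\end{lemma}

\begin{proof}
At $t=0$ both bounds hold with $2\kappa$ in place of $3\kappa$. For $r_j>R$, the first holds because $w_j(0)\geq e^{\theta R/20}$.

Let $u_j=\dist(y_j,x^t_j)$. On $B_t$ the feedback cancels $A_0$, up to the error in property 1. So as long as $u_l\leq\eps$ on $B_t$,
\begin{equation}\label{e=gron}
\dot u_j\leq\lambda\,1_{j\notin B_t}\,u_j+O(\eps)\sum_ke^{-4|j-k|}u_k.
\end{equation}
The growth of $w_j$ absorbs the first term. Hence $\sup_ju_j/w_j$ grows by at most $e^{O(\eps)t}$, which proves the first bound.

For a frame field $Z$ at site $j$, (\ref{e=cont}) gives
$$(\partial_t+X+\mathcal C_t+\dv\mathcal C_t)(ZG_t)=[X+\mathcal C_t,Z]\,G_t-(Z\dv\mathcal C_t)\,G_t.$$
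The evolution on the left preserves the $L^1(\mu)$ norm, and $|Z\dv\mathcal C_t|\leq C$. On the support of $G_t$, the same cancellation shows that $[X+\mathcal C_t,Z]$ equals $-1_{j\notin B_t}A_0Z$ plus a vector of size $O(\eps)e^{-4|j-k|}$ at each site $k$. So the numbers $\max_Z\|ZG_t\|_1$ satisfy (\ref{e=gron}) with a constant added on the right. The second bound follows in the same way.
\end{proof}

\begin{lemma}\label{l=feedback}
$|\nu_n(F\circ\phi^{-n})-\nu(F)|\leq\delta^{\theta/2}$ for small $\delta$.
\end{lemma}

\begin{proof}
Put $F_t=F\circ\phi^{-t}\in\cH$. By (\ref{e=cont}),
$$\frac d{dt}\,\nu_t(F_t)=\frac d{dt}\,\mu(F\cdot G_t\circ\phi^t)=-\mu\big(F_t\dv(G_t\mathcal C_t)\big).$$
Consider the stable term with index $l\in B_t$; the unstable terms are the same. With $G=\sigma_lG_t$,
$$\dv(G\bar Y^s_l)=Y^s_lG+G\dv\bar Y^s_l+(\bar Y^s_l-Y^s_l)G.$$
By Lemmas~\ref{l=hopf} and \ref{l=size}, the first two terms contribute at most $C\|G\|_1\leq C\delta^{1-3\kappa}$. For the third, use property 3 with $\omega_k=e^{-|k-l|}$. Since $w_k\leq e^{|k-l|}$, we have $d_\omega(y,x^t)\leq\delta^{\theta-\kappa}$ on the support of $G_t$. So there $\bar Y^s_l-Y^s_l$ has size at most $C\delta^{\theta-\kappa}e^{-3|k-l|}$ at site $k$. Also $\|\nabla_kG\|_1\leq C\delta^{-6\kappa}e^{|k-l|}$. The third term therefore contributes at most $C\delta^{\theta-7\kappa}$. Summing over the $O(R^d)$ indices $l$ and integrating in $t$ gives the lemma.
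\end{proof}

\begin{lemma}\label{l=merge}
Let $\ell_j$ be the supremum of $\dist(y_j(n),y'_j(n))$. Then
$$\ell_j\leq\delta^{3/2}\quad\hbox{if }r_j\leq0.7R,\qquad\hbox{and}\qquad\ell_j\leq\delta^{-C}e^{-\theta(r_j-R/2)}\quad\hbox{for all }j.$$
\end{lemma}

\begin{proof}
By property 3, the two feedback fields differ by at most $Ce^{-\theta r_j}$ at site $j$. The initial points agree where $r_j>R/2$. Gronwall's inequality for $\sup_je^{\theta r_j}\dist(y_j,y_j')$ gives the second bound.

For the first, write $y_j(t)=x^t_j\exp v_j(t)$ when $r_j\leq0.8R$, and put $v_j=0$ elsewhere. Define $v'$ likewise. By Lemma~\ref{l=size} and the definition of $\tilde A$,
$$\big|\dot v_j-(\tilde A(x^t)v)_j\big|\leq C\delta^{2-6\kappa}+Ce^{-(0.8R-r_j)_+}.$$
By Duhamel's formula, $v(n)$ is within $\delta^{2-7\kappa}$ of $L_n(x)v(0)$ on $\{r_j\leq0.7R\}$. In the same way, $v'(n)$ is within $\delta^{2-7\kappa}$ of $L_n(x')v'(0)$ there. The first estimate in (\ref{e=hol}) and the definition of $h$ give $|v'(0)-\Theta v(0)|_\infty\leq Ce^{-\theta R/2}$. The second gives
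$$|L_n(x')\Theta v(0)-L_n(x)v(0)|_\infty\leq C\delta^{2/3}\delta^{1-\kappa}.$$
Finally, $\dist(x^n_j,x'^{\,n}_j)\leq C_0\delta^4$. These errors add up to less than $\delta^{3/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p=transport}]
Apply Lemma~\ref{l=smooth} to $\nu_n$, $\nu'_n$ and $F\circ\phi^{-n}$, with $K_j=3\delta^{-1-3\kappa}w_j(n)$. The sites with $r_j\leq0.7R$ contribute at most $CR^d\delta^{1/4-2\kappa}$. At the others, $K_j\ell_j\leq\delta^{-C}e^{-\theta(r_j-R/2)/2}$, so their total contribution is smaller than any power of $\delta$. Now use Lemma~\ref{l=feedback} for both processes.
\end{proof}

\section{Freezing}\label{s=freeze}

Choose $s_0>0$ so small that
$$(z,s,u)\longmapsto z\exp(sS)\exp(uU)$$
embeds $\gamma\times[-s_0,s_0]^2$ onto a tube in $T^1\Sigma$ whose projection misses $\mathcal O$. Inside the tube, let $\W^s=\{u=0\}$ and $\W^u=\{s=0\}$. The free forward orbit of a point of $\W^s$ stays in $\W^s$. By uniqueness of solutions, a site with $z_j\in\W^s$ never interacts in the future. Similarly, a site with $z_j\in\W^u$ has never interacted in the past.

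\begin{proof}[Proof of Proposition~\ref{p=freeze}]
The horocycle flow on $T^1\Sigma$ is minimal \cite{He}. By compactness there is $a_0$ such that every $z$ can be moved into $\W^s\cap\{|s|<s_0/2\}$ by some $\exp(aU)$ with $|a|\leq a_0$. Choose such a number $a_j$ for each $j\in B$.

Starting at $x$, follow an integral curve of $\sum_{j\in B}a_jY^u_j$ for unit time. The field is bounded and continuous, so such a curve exists as a limit of Euler polygons. By property 1, each site of $B$ arrives within $O(\eps)$ of its target. Its tube coordinate $u_j$ is then $O(\eps)$. Repeat the step with $a_j=-u_j$. This multiplies $\max_B|u_j|$ by $O(\eps)$, and it changes each $s_j$ by at most $O(\eps)\max_B|u_j|$. Iterating, we converge to a configuration $x'$ with $z'_j\in\W^s$ for all $j\in B$.

The whole path has velocity $Y^ua$, where $a$ is supported in $B$ and $\int|a|_\infty\leq a_0+1$. By property 2, the length at site $j$ of its image under $\phi^{-t}$ is at most $2(a_0+1)e^{-t/2-4r_j}$. So $(x,x')$ is a $B$-link. Since $E\log\chi$ is bounded, each $\chi(\rho_j)$ has changed by a bounded factor. If $B$ is isolated, property 5 lets us choose the path without moving any site outside $B$.

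Obtain $x''$ by sliding each $z_j'$, $j\in B$, along its stable horocycle to $\gamma$. For $t\geq0$ the sites of $B$ move freely in both $x'$ and $x''$, and all other sites have identical trajectories. So $(x',x'')$ is a $B$-link.
\end{proof}

\section{Energy exchange}\label{s=energy}

It remains to prove Proposition~\ref{p=energy}. Call a sealed configuration {\em frozen} if all sites of $D$ are frozen. By Lemma~\ref{l=isolated} and Taylor's formula, the map of a link that changes only an isolated set $B\subset D$ takes any packet to a matched one. So by Propositions~\ref{p=transport} and \ref{p=freeze} with $B=D$, we may assume that $x$ and $x'$ are frozen. Every subset of $D$ is then isolated.

We move energy between two neighbors, labeled $1$ and $2$, by sending them once through the window. The computation is the Melnikov approximation to a scattering map; see \cite{DLS}. In the closed system formed by the two sites, an {\em excursion} is a backward link $(y^-,y)$ followed by a forward link $(y,y^+)$, where both sites are frozen in $y^-$ and in $y^+$. Its holonomy is the product of the two holonomies.

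\begin{lemma}\label{l=exc}
There is $c>0$ such that the following hold for all speeds $\rho=(\rho_1,\rho_2)$, with $\alpha=c\,\eps^2\chi(\rho_1)\chi(\rho_2)$.
\begin{enumerate}
\item[(a)] For each $|b|\leq\alpha$, some excursion starts with the speeds $\rho$ and changes $(\cE_1,\cE_2)$ by $(b,-b)$.
\item[(b)] Some excursion ends with the speeds $\rho$ and has a holonomy $\Theta$ with $|d\cE_1(\Theta T_1)|\geq\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $V$ as a function on $T^1\Sigma\times T^1\Sigma$. The points homoclinic to $\gamma$ are dense, so two of them satisfy $V(\zeta_1,\zeta_2)>0$. For $\tau\in\R$ and $\rho\in[1,\lambda]^2$, define
$$z_1(t)=\zeta_1\exp((\tau+\rho_1t)T),\qquad z_2(t)=\zeta_2\exp(\rho_2tT),$$
$$m(\tau,\rho)=\int_\R V(z_1(t),z_2(t))\,dt.$$
The function $m$ is smooth, and it vanishes when $|\tau|$ is at least some $\tau_0$. Since $V\geq0$, $m(0,\rho)$ has a positive lower bound. So there is $c_1>0$ such that, for each $\rho$, the derivative $\partial_\tau m$ takes both values $\pm c_1$, and $|\partial_\tau^2m|\geq c_1$ somewhere.

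Choose $t_0$ such that, for $|\tau|\leq\tau_0$ and all $\rho$, the points $z_i(-t_0)$ and $z_i(t_0)$ lie in the middle halves of $\W^u$ and $\W^s$. Start the coupled system at time $-t_0$ from the points $z_i(-t_0)\exp(u_iU)$, with speeds $\rho$. In the variables $(z,\rho)$ the equations are smooth up to $\eps=0$ and up to the boundary of $[1,\lambda]^2$. Also $U$ is transverse to $\W^s$. The implicit function theorem therefore gives smooth functions $u_i(\tau,\rho,\eps)$, zero at $\eps=0$, for which both sites lie in $\W^s$ at time $t_0$. The resulting orbit $y^t$ is asymptotic to frozen orbits in both directions of time, with constants independent of $\eps$. It defines an excursion.

Let $\Delta$ be the change in $\cE_1$ along this orbit. The change in $\cE_2$ is $-\Delta$. By (\ref{e=speed}), $\chi(\rho_i(t))$ is $\chi(\rho_i)$ times a smooth positive function equal to $1$ at $\eps=0$. Using (\ref{e=speed}) again,
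$$\Delta=\eps^2\chi(\rho_1)\chi(\rho_2)\,\hat\Delta(\tau,\rho,\eps),\qquad\hat\Delta(\tau,\rho,0)=-\rho_1\,\partial_\tau m,$$
where $\hat\Delta$ is smooth. For small $\eps$, the intermediate value theorem gives (a).

For (b), fix $\tau$ with $|\partial_\tau^2m|\geq c_1$ at the desired final speeds. On the segment where $\cE_1+\cE_2$ has the desired value, the map $\cE_1\mapsto\cE_1+\Delta$ is continuous and fixes both endpoints. So some initial speeds lead to the desired final ones. They differ from them by $O(\eps^2)$ and have comparable values of $\chi$. Hence $|\partial_\tau\Delta|\geq\alpha$ if $c$ is small.

It remains to show that $d\cE_1(\Theta T_1)=\partial_\tau\Delta$. Let $J(t)=\partial_\tau y^t$, a solution of the linearized equation. Let $N(t)$ be the span of the vectors $Y^s_i$ and $Y^u_i$ at $y^t$. This subspace is invariant under the linearized flow, and it contains the range of $\tilde A-A$. So $L_t(y)$ maps $N(0)$ onto $N(t)$ and agrees with $D\phi^t$ modulo $N(t)$.

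As $t\to-\infty$ we have $J(t)=T_1+O(e^{t})$, while $L_t(y^-)T_1=T_1$. The holonomy of the first link therefore sends $T_1$ to
$$v=\lim_{t\to-\infty}L_t(y)^{-1}J(t)\in J(0)+N(0).$$
Thus $L_t(y)v-J(t)\in N(t)$. As $t\to+\infty$, this vector has size at most $Cte^{O(\eps)t}$, because $J(t)$ is a variation through orbits lying in $\W^s$. On the other hand, $d\cE_1$ annihilates $S_i$ and $U_i$. By property 3, applied to $y^t$ and the orbit of $y^+$, its restriction to $N(t)$ has norm at most $Ce^{-\theta t/2}$. Since $L_t(y^+)$ preserves $d\cE_1$, we conclude that
$$d\cE_1(\Theta T_1)=\lim_{t\to+\infty}d\cE_1(L_t(y)v)=\lim_{t\to+\infty}d\cE_1(J(t))=\partial_\tau\Delta.$$
\end{proof}

We can also move one site at a time. If $\{j\}$ is isolated, then multiplying $z_j$ by $\exp(aS)$ or $\exp(aU)$, with $|a|\leq1$, gives a link. Its holonomy is the identity, because the block of $\tilde A$ at $j$ depends only on $\rho_j$. Every element $g$ of a given compact subset of $PSL(2,\R)$ is a product of boundedly many such factors. By Proposition~\ref{p=transport}, the map
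\begin{equation}\label{e=slide}
x_j\exp v_j\longmapsto x_j\,g\exp v_j
\end{equation}
takes each $\delta^{-3\kappa/4}$-packet at $x$ to a measure related to it by $\approx$. In particular, we may change the positions of the sites of $D$ along $\gamma$ at will. We do so without comment before and after each excursion.

\begin{lemma}\label{l=shape}
If $\nu$ and $\nu'$ are matched packets at the same frozen configuration $x$, then $\nu\approx\nu'$.
\end{lemma}

\begin{proof}
For $\xi\in\g^D$ let $\tau_\xi(x\exp v)=x\exp(v+\xi)$, acting on the sites of $D$. Call a bounded vector $\xi$ {\em free} if $(\tau_{s\xi})_*\tilde\nu\approx\tilde\nu$ for all $|s|\leq\delta^{1-2\kappa/3}$ and all $\delta^{-2\kappa/3}$-packets $\tilde\nu$ at $x$.

The vectors $S_j,U_j,T_j$ are free. Indeed, on the support of $\tilde\nu$, the map $\tau_{s\xi}$ differs from (\ref{e=slide}) with $g=\exp(s\xi)$ by at most $\delta^{2-2\kappa}$, so Lemma~\ref{l=smooth} applies.

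For each pair of neighbors in $D$, the vector $\Theta T_1$ of Lemma~\ref{l=exc}(b) is free as well. To see this, note that the maps of the two links are linear in exponential coordinates, and that their composition conjugates $\tau_{sT_1}$ to $\tau_{s\Theta T_1}$. Now use Proposition~\ref{p=transport} and the freeness of $T_1$ at the start of the excursion.

By Lemma~\ref{l=isolated}, all these vectors lie in the hyperplane $\mathcal K=\ker d\cE_D(x)\subset\g^D$. Choose a spanning tree of $D$. Given $\xi\in\mathcal K$, we can cancel all the numbers $d\cE_j(\xi)$ by subtracting multiples of the vectors attached to the edges of the tree, starting from its leaves. What remains is a combination of the $S_j,U_j,T_j$. So $\xi$ is a combination of at most $4|D|$ free vectors, with coefficients bounded by a tame multiple of $|\xi|$.

Let $\zeta=\xi+sE_0$, where $\xi$ is uniform in the Euclidean ball of radius $\delta^{1-\kappa/2}$ in $\mathcal K$, and $s$ is independent and uniform in $[-\delta^{3/2},\delta^{3/2}]$. By the above, and by Lemma~\ref{l=smooth} for the term $sE_0$, we have $(\tau_\zeta)_*\nu\approx\nu$ and $(\tau_\zeta)_*\nu'\approx\nu'$, uniformly in $\zeta$.

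Finally, take a coupled pair $y,y'$, with coordinates $v,v'$ on $D$. Then $v-v'=\xi'+s'E_0$, where $\xi'\in\mathcal K$ and both $|\xi'|/\delta$ and $|s'|/\delta^2$ are tame. The laws of $v+\zeta$ and $v'+\zeta$ therefore differ in total variation by at most a tame multiple of $\delta^{\kappa/2}$. Since $y=y'$ off $D$, the same bound holds for the averages over $\zeta$ of $F(\tau_\zeta y)$ and $F(\tau_\zeta y')$. Integrating over the coupling gives $\nu\approx\nu'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p=energy}]
Recall that $x$ and $x'$ are frozen. Their energy vectors $(\cE_j)_{j\in D}$ have the same sum. Since $\chi$ is comparable to the distance to the endpoints of $[1,\lambda]$, the numbers $1/\chi(\rho_j)$ are tame along the segment joining these vectors. Cut the segment into $N$ equal steps. Write each step as a sum of transfers along the edges of a spanning tree, each of size at most $C|D|/N$. For a large enough tame $N$, every transfer is allowed by Lemma~\ref{l=exc}(a). We obtain a chain of frozen configurations
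$$x=x_{(0)},\ x_{(1)},\ \dots,\ x_{(k)}=x',$$
with $k$ tame, in which consecutive terms are joined by moves (\ref{e=slide}) and at most one excursion.

Let $\nu_i$ be the image of $\nu$ under the map $x\exp v\mapsto x_{(i)}\exp(Q_iv)$ on $D$. Here $Q_i$ multiplies the $E_j$-coordinate by the ratio of the values of $\rho_j\chi(\rho_j)$ at $x$ and at $x_{(i)}$, and it fixes the other coordinates. This map preserves $\cE_D$ to first order. So $\nu_i$ is a packet at $x_{(i)}$ that is matched with $\nu$, with bounds independent of $i$.

Carry $\nu_i$ along the links from $x_{(i)}$ to $x_{(i+1)}$. By Proposition~\ref{p=transport} and Lemma~\ref{l=isolated}, the result is a packet $\tilde\nu_i\approx\nu_i$ that is matched with $\nu_i$, and hence with $\nu_{i+1}$. Lemma~\ref{l=shape} gives $\nu_i\approx\nu_{i+1}$, uniformly in $i$. It also gives $\nu_k\approx\nu'$. Since $k$ is tame, $\nu=\nu_0\approx\nu'$.
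\end{proof}

\end{document}
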